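\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\Sn}{{\mathbb S}^{n-1}}
\newcommand{\HH}{\mathscr{H}^{n-1}}
\newcommand{\D}{\mathsf D}
\newcommand{\W}{\mathcal W}
\newcommand{\Pw}{\mathcal P}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\Rg}{\mathcal R}
\newcommand{\E}{\mathscr E}
\newcommand{\sm}{\smallsetminus}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\esssup}{\mathop{\rm ess\,sup}}

\title[Cohesive cracks with free path]{Quasistatic growth of cohesive cracks with free path in linearized and nonlinear elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

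\begin{document}

\begin{abstract}
We prove the existence of quasistatic evolutions for the cohesive zone model of Dal Maso and Zanini without prescribing the crack path. The result holds in every dimension, for vector-valued deformations and for bounded cohesive laws with an activation energy, which may depend on the fracture mode. In nonlinear elasticity we assume a form of strict subadditivity. In linearized elasticity we assume that the toughness is less than twice the activation energy.
\end{abstract}

\maketitle

\section{INTRODUCTION}

This paper deals with the quasistatic growth of a cohesive crack whose path is not known in advance. The model is that of Dal Maso and Zanini \cite{DZ}: the energy spent at a point of the crack is the largest value reached there by a given function of the opening. They proved that an evolution exists, in nonlinear and in linearized elasticity, when the crack is confined to a given $C^1$ hypersurface \cite[Theorem~3.10 and Section~7]{DZ}.

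Other irreversibility laws were later studied on a prescribed path \cite{CT,CLO} and in dimension one \cite{BCI}. Free cracks were treated in brittle fracture, in the antiplane case \cite{FL}, in nonlinear elasticity \cite{DFT}, and in planar linearized elasticity \cite{FS}. The work closest to ours is by Crismale and Friedrich \cite{CF}. They removed the prescribed path from the model of \cite{DZ} for scalar displacements, the Dirichlet integral, bounded boundary data, and a bounded increasing law $g(|[u]|)$ such that $g(0+)>0$ and $g-g(0+)$ is subadditive.

Our existence result, Theorem~\ref{main}, covers these energies and goes further in two directions. In nonlinear elasticity it allows vector-valued deformations, quasiconvex bulk energies, and cohesive laws that are neither radial nor monotone and that distinguish opening from sliding. It also holds in linearized elasticity, in every dimension, provided the toughness is less than twice the activation energy. No bound on the displacements and no confining force is assumed. The restrictions that remain are discussed in Section~\ref{last}.

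The difficulty, pointed out in \cite{CF}, is that the discrete-time cracks might oscillate or split into several sheets, and then stability would be lost in the limit. As in \cite{CF}, we use a coarse subdivision of the time interval and follow a point of the crack from the first time at which it opens. In the vectorial case, however, the opening can change direction without dissipating energy, so its variation in time is not controlled. We therefore estimate a purely geometric quantity: a weighted area of those crack faces which touch the two main parts of the body. This quantity does not increase when fragments break off, except for the errors in minimality (Lemma~\ref{clean} and Theorem~\ref{sheet}). It follows that the discrete cracks are asymptotically single flat sheets, onto which jumps can be transferred in the spirit of \cite{FL}.

To identify the main parts of the body in linearized elasticity we need a substitute for the coarea formula. In the plane a piecewise Korn inequality serves this purpose \cite{FS}. Here we use Lemma~\ref{gap}, which holds in any dimension.

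\section{SETTING}

Let $n\ge2$ and $1<p<\infty$. Let $\Omega\subset\Omega'$ be bounded open subsets of $\RR^n$ with Lipschitz boundary. The body occupies $\Omega$, and the Dirichlet boundary is $\partial_0\Omega:=\Omega'\cap\partial\Omega$. We treat two cases together.
\begin{itemize}
\item[(N)] \emph{Nonlinear elasticity.} The function space is $GSBV^p(\Omega';\RR^m)$, $m\ge1$, the strain is $\D u:=\nabla u$, and $\Rg$ is the set of constant maps.
\item[(L)] \emph{Linearized elasticity.} Here $m=n$, the space is $GSBD^p(\Omega')$, $\D u:=Eu$ is the approximate symmetric gradient, and $\Rg$ is the set of rigid motions $x\mapsto Ax+b$ with $A$ skew-symmetric.
\end{itemize}
For these spaces see \cite{AFP,DFT,DM}. Their elements satisfy $\D u\in L^p$ and $\HH(J_u)<\infty$, where $J_u$ is the jump set. They have finite one-sided traces on rectifiable sets, and can be pasted along the boundaries of sets of finite perimeter. By \emph{rectifiable} we mean countably $(\HH,n-1)$-rectifiable and of finite measure. Relations between such sets, and between functions defined on them, are understood $\HH$-a.e.

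Let $X$ be the set of functions in the above space which vanish a.e.\ on $\Omega'\sm\Omega$. The boundary datum $\psi$ is absolutely continuous from $[0,T]$ into $W^{1,p}(\Omega;\RR^m)$, and we set $\dot\psi(t):=0$ where the derivative does not exist. We write the deformation as $u+\psi(t)$, with $u\in X$. Cracks may then lie in $\Omega\cup\partial_0\Omega$.

The bulk energy density is a Carath\'eodory function $W(x,\xi)$ such that
\begin{itemize}
\item[$(W_1)$] $W(x,\cdot)$ is $C^1$, quasiconvex in case (N), and convex in case (L);
\item[$(W_2)$] $a_0|\xi|^p-b_0(x)\le W(x,\xi)\le a_1|\xi|^p+b_0(x)$, with $a_0,a_1>0$ and $b_0\in L^1(\Omega)$ nonnegative.
\end{itemize}
These conditions imply $|\partial_\xi W(x,\xi)|\le C(|\xi|^{p-1}+b_0(x)^{1-1/p})$. The bulk energy and the power of the boundary datum are
\begin{gather*}
\W(t,u):=\int_\Omega W(x,\D u+\D\psi(t))\,dx,\\
\Pw(t,u):=\int_\Omega\partial_\xi W(x,\D u+\D\psi(t)):\D\dot\psi(t)\,dx,
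\end{gather*}
so that $\W(t,u)-\W(s,u)=\int_s^t\Pw(\tau,u)\,d\tau$.

Let $\hat\RR^m:=\RR^m\cup\{\infty\}$ be the one-point compactification of $\RR^m$. The cohesive law is a continuous function
$\varphi\colon\overline{\Omega'}\times\hat\RR^m\times\Sn\to(0,\infty)$
with $\varphi(x,-a,-\nu)=\varphi(x,a,\nu)$. We call $\varphi_0(x,\nu):=\varphi(x,0,\nu)$ the \emph{activation energy} and $\varphi(x,\infty,\nu)$ the \emph{toughness}, and we put $h:=\varphi/\varphi_0$. We assume that
\begin{itemize}
\item[$(\varphi_1)$] $\varphi(x,0,\nu)\le\varphi(x,a,\nu)\le\varphi(x,\infty,\nu)$;
\item[$(\varphi_2)$] the positively $1$-homogeneous extension of $\varphi(x,a,\cdot)$ satisfies $\varphi(x,a,\xi+\xi')<\varphi(x,a,\xi)+\varphi(x,a,\xi')$ for all $a\in\hat\RR^m$ and all linearly independent $\xi,\xi'$;
\item[$(\varphi_3)$] there is $\kappa\in(0,1)$ such that, for all $x,\nu,\nu'$ and all $a,b\in\RR^m$,
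\begin{align*}
h(x,a+b,\nu)&\le h(x,a,\nu)+h(x,b,\nu')-\kappa&&\text{in case (N)},\\
h(x,a,\nu)&\le2-\kappa&&\text{in case (L)}.
\end{align*}
\end{itemize}

\begin{example}
(a) If $\varphi$ does not depend on $\nu$, as in \cite{DZ}, then $(\varphi_2)$ is automatic. By $(\varphi_1)$ and compactness, $(\varphi_3)$ in case (N) is then equivalent to
$\varphi(x,a+b)<\varphi(x,a)+\varphi(x,b)$.
The corresponding weak inequality is necessary for the lower semicontinuity of the crack energy, as one sees by splitting a crack into two parallel ones.

(b) Let $\varphi=g(|a|)$, with $g$ continuous, concave, nondecreasing, bounded, and $g(0)>0$. All hypotheses hold in case (N). They hold in case (L) if $\sup g<2g(0)$.

(c) Let $m=n$ and $\varphi=1+G(1-e^{-\delta})$, where $G>0$ and
$\delta^2=(a\cdot\nu)^2+c^2|a-(a\cdot\nu)\nu|^2$
defines the mixed-mode effective opening used in \cite{OP}. As $c\to1$, the function $\varphi(a,\cdot)$ becomes $C^2$-close to a constant on $\Sn$, uniformly in $a$. Hence for $c$ near $1$ all hypotheses hold in case (N), and also in case (L) if $G<1$.
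\end{example}

For $u\in X$ we set $\phi[u](x):=\varphi(x,[u](x),\nu_u(x))$ on $J_u$ and $\phi[u]:=0$ elsewhere. The internal variables form the set $\G$ of Borel functions $\gamma\ge0$ on $\Omega'$ such that $\Gamma:=\{\gamma>0\}$ is rectifiable, $\gamma\ge\varphi_0(x,\nu_\Gamma)$ on $\Gamma$, and
$\|\gamma\|_1:=\int\gamma\,d\HH<\infty$.
Note that $\phi[u]\in\G$. From now on, integrals written without a differential are taken with respect to $\HH$.

\section{Definition and properties of quasistatic evolutions}

The total energy is $\E(t)(u,\gamma):=\W(t,u)+\|\gamma\|_1$. The following definition is that of \cite{DZ}, without the constraint on the position of the crack.

\begin{definition}\label{def}
A pair $(u,\gamma)\in X\times\G$ is \emph{globally stable} at time $t$ if $\phi[u]\le\gamma$ and
\begin{equation}\label{stab}
\W(t,u)\le\W(t,v)+\|(\phi[v]-\gamma)^+\|_1\qquad\text{for every }v\in X.
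\end{equation}
An \emph{irreversible quasistatic evolution} is a map $t\mapsto(u(t),\gamma(t))$ from $[0,T]$ into $X\times\G$ such that
\begin{itemize}
\item[(a)] $(u(t),\gamma(t))$ is globally stable at time $t$, for every $t$;
\item[(b)] $\gamma(s)\le\gamma(t)$ for $s\le t$;
\item[(c)] $t\mapsto\Pw(t,u(t))$ is integrable and, for every $t$,
\[
\E(t)(u(t),\gamma(t))=\E(0)(u(0),\gamma(0))+\int_0^t\Pw(s,u(s))\,ds .
\]
\end{itemize}
\end{definition}

Taking $v=0$ in \eqref{stab} bounds $\|\D u\|_p$ uniformly in $t$. We shall use the following fact (see \cite[Lemma~4.9]{DFT}): if $\Phi_k$ is bounded in $L^p$ and $\Psi_k\to0$ in $L^p$, then
\begin{equation}\label{unif}
\partial_\xi W(x,\Phi_k+\Psi_k)-\partial_\xi W(x,\Phi_k)\rightharpoonup0\quad\text{weakly in }L^{p/(p-1)}.
\end{equation}
Given $C_*>0$, let $Y$ be the Banach space of bounded real functions on $\{u\in X:\|\D u\|_p\le C_*\}$. By \eqref{unif}, $\Pw(t,\cdot)\in Y$ depends continuously on $(\D\psi(t),\D\dot\psi(t))\in L^p\times L^p$. Therefore $t\mapsto\Pw(t,\cdot)$ is Bochner integrable with values in $Y$.

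The next theorem and its proof are adapted from \cite[Theorems~3.6 and~3.7]{DZ}.

\begin{theorem}\label{lower}
If {\rm(a)} and {\rm(b)} hold and $t\mapsto\Pw(t,u(t))$ is measurable, then the inequality $\ge$ holds in {\rm(c)}. Every irreversible quasistatic evolution satisfies
\begin{equation}\label{memory}
\gamma(t)=\gamma(0)\vee\esssup_{0\le s\le t}\phi[u(s)].
\end{equation}
\end{theorem}

\begin{proof}
Let $0=s_0<\dots<s_N=t$. Testing stability at $s_{i-1}$ with $u(s_i)$ and summing, we get
\[
\E(t)(u(t),\gamma(t))-\E(0)(u(0),\gamma(0))\ge\sum_i\int_{s_{i-1}}^{s_i}\Pw(s,u(s_i))\,ds.
\]
For a Bochner integrable function $f$ there are subdivisions for which $\sum_i\int_{s_{i-1}}^{s_i}\|f(s_i)-f(s)\|\,ds$ is arbitrarily small \cite[Lemma~4.12]{DFT}. The choice $f(s):=(\Pw(s,u(s)),\Pw(s,\cdot))\in\RR\times Y$ gives the first assertion.

Let $\tilde\gamma(t)\le\gamma(t)$ be the right-hand side of \eqref{memory}. Then $(u(t),\tilde\gamma(t))$ satisfies (a) and (b). The first assertion and (c) give $\|\tilde\gamma(t)\|_1\ge\|\gamma(t)\|_1$, which proves \eqref{memory}.
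\end{proof}

Our main result is the following.

\begin{theorem}\label{main}
Assume $(W_1)$, $(W_2)$, and $(\varphi_1)$--$(\varphi_3)$, in case {\rm(N)} or in case {\rm(L)}. For every pair $(u_0,\gamma_0)\in X\times\G$ which is globally stable at time $0$ there is an irreversible quasistatic evolution starting from $(u_0,\gamma_0)$.
\end{theorem}

\section{Some tools}

We fix $q\in(1,p)$. A sequence $u_k$ in $X$ is \emph{bounded} if $\|\D u_k\|_p+\HH(J_{u_k})$ is bounded. Since detached pieces may escape to infinity, we use the following convergence.

\begin{definition}\label{conv}
A bounded sequence $u_k$ \emph{converges to} $(u,\Sigma)$, with $u\in X$, if $\D u_k\rightharpoonup\D u$ in $L^p$ and there are a Caccioppoli partition $(V_l)$ of $\Omega'$ and maps $r_k^l\in\Rg$ such that
\begin{itemize}
\item[(a)] $\Sigma=\Omega'\cap\bigcup_l\partial^*V_l$, and $u_k-r^l_k\to u$ in measure on $V_l$;
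\item[(b)] for $l\ne l'$, $|r_k^l-r_k^{l'}|\to\infty$ locally uniformly outside a closed $\HH$-null set;
\item[(c)] the measures $|\D u_k|^p\,dx+\HH\llcorner J_{u_k}$ converge weakly$^*$, and $|\D u_k|^q$ converges weakly in $L^{p/q}$.
\end{itemize}
We set $\phi[u,\Sigma]:=\varphi(x,\infty,\nu_\Sigma)$ on $\Sigma$ and $\phi[u,\Sigma]:=\phi[u]$ elsewhere. By $(\varphi_1)$ we have $\phi[u]\le\phi[u,\Sigma]$.
\end{definition}

\begin{lemma}\label{compact}
Every bounded sequence has a convergent subsequence. If $u_k\to(u,\Sigma)$, then $\W(t,u)\le\liminf_k\W(t,u_k)$. If in addition $\W(t,u_k)\to\W(t,u)$, then $\Pw(t,u_k)\to\Pw(t,u)$.
\end{lemma}

\begin{proof}
In case (L), \cite[Theorem~1.1]{CC} provides a subsequence, a Caccioppoli partition, rigid motions, and $u\in GSBD^p(\Omega')$ such that (a) holds, $Eu_k\rightharpoonup Eu$, and $|r_k^l-r_k^{l'}|\to\infty$ a.e.\ for $l\neq l'$. Along a further subsequence each difference, divided by its norm, tends to a nonzero rigid motion. The zero set of the latter is contained in an affine subspace of dimension $n-2$, and (b) follows.

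In case (N) we apply the same theorem to $(u_k^i,0,\dots,0)$, for each component $u^i_k$. The last $n-1$ components of the resulting rigid motions converge. By skew-symmetry their gradients converge, so the motions can be replaced by constants. We then take the common refinement of the $m$ partitions. The sequence $u_k-\sum_lr_k^l1_{V_l}$ is bounded in $GSBV^p$ and converges in measure. By Ambrosio's theorem \cite[Theorem~4.36]{AFP} its limit is in $GSBV^p$ and the gradients converge weakly.

In both cases, if $|V_l\sm\Omega|>0$, then $r_k^l$ converges. This happens for at most one $l$, and for that index we can take $r_k^l=0$. Thus $u\in X$. A further subsequence satisfies (c).

For every $\Phi\in L^p$ the functional $\int_\Omega W(x,\D u+\Phi)\,dx$ is lower semicontinuous along $u_k$. In case (L) this follows from convexity. In case (N) we apply to $u_k-\sum_lr_k^l1_{V_l}$ the lower semicontinuity of quasiconvex Carath\'eodory integrals with $p$-growth along bounded sequences in $GSBV^p$ converging in measure (\cite{Kr}, \cite[Theorem~2.8]{DFT}).

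For the last assertion we argue as in \cite{FM}. Take $\Phi=\D\psi(t)+s\D\dot\psi(t)$. By \eqref{unif} the functional equals $\W(t,u_k)+s\Pw(t,u_k)+o(s)$, uniformly in $k$. Hence $s\Pw(t,u)\le\liminf_ks\Pw(t,u_k)+o(s)$ for $s$ of either sign.
\end{proof}

We recall the Poincar\'e--Korn inequality of \cite{CCS}. Let $O$ be a bounded connected Lipschitz open set and $1<s<\infty$. For every $v\in GSBD^s(O)$ there are a set $\omega\subset O$ and a rigid motion $r$ such that
\begin{equation}\label{korn}
|\omega|\le C\HH(J_v)^{\frac n{n-1}},\qquad\int_{O\sm\omega}|v-r|^s\,dx\le C\int_O|Ev|^s\,dx,
\end{equation}
with $C=C(O,s)$. The same holds in $GSBV^s$, with $r$ constant and $\nabla v$ in place of $Ev$ \cite{DCL}.

Let $B$ be the unit ball of $\RR^n$. The next lemma shows that a function with small strain almost omits some range of values, even if its jump set is not small. The counting of segments in Step~1 is similar in spirit to the use of the kinematic formula in \cite{CKN}.

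\begin{lemma}\label{gap}
For all $M,\eta>0$ there is $C_0=C_0(n,q,M,\eta)$ with the following property. Let $\varepsilon>0$ and $v\in GSBD^q(B)$, with $\HH(J_v)\le M$ and $\|Ev\|_q\le\varepsilon$. Then there is $t\in[\varepsilon,C_0\varepsilon]$ such that almost all of $\{t\le|v|\le2t\}$ is covered by countably many balls whose radii satisfy $\sum_i\rho_i^{n-1}\le\eta$.
\end{lemma}

\begin{proof}
We extend $v$ by zero and increase $M$ accordingly. Constants $c,C$ depend only on $n,q,M,\eta$. We call $\sum_i\rho_i^{n-1}$ the \emph{size} of a family of balls. Put $\vartheta:=1-1/q$ and
\[
\mu:=\HH\llcorner J_v+\varepsilon^{-q}|Ev|^q\,dx,\qquad\mu(\RR^n)\le M+1.
\]
Let $Z$ be the set of points $x$ with $\mu(B(x,s))>Ls^{n-1}$ for some $s>0$. By Vitali's covering lemma we can fix $L=L(n,M,\eta)$ so that $Z$ is covered by a family of size at most $\eta/2$.

A dyadic cube $Q$ of side $\ell=\ell_Q$ is \emph{light} if $\mu(Q)\le c_0\ell^{n-1}$. By \eqref{korn} and Chebyshev's inequality we can fix $c_0=c_0(n,q)$ so that every light cube has a rigid motion $r_Q$ and a subset $G_Q$ with
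\begin{equation}\label{light}
|Q\sm G_Q|\le4^{-n-2}|Q|,\qquad|v-r_Q|\le C\varepsilon\ell^\vartheta\ \text{ on }G_Q.
\end{equation}
Let $K\ge4\sqrt n$, to be fixed in Step~2. A light cube is \emph{terminal} if, for at least one quarter of the pairs $(y,\xi)\in Q\times\Sn$, both segments $[y,y\pm K\ell\xi]$ meet $J_v$.

\emph{Step 1. The terminal cubes satisfy $\sum\ell_Q^{n-1}\le16KM$.}
Let $F_{\ell,\xi}$ be the set of all $y$ for which both segments $[y,y\pm K\ell\xi]$ meet $J_v$. The sum is at most $4$ times the mean over $\xi$ of $\sum_\ell\ell^{-1}|F_{\ell,\xi}|$, where $\ell$ runs over the integer powers of $2$.

Almost every line parallel to $\xi$ meets $J_v$ in finitely many points. An interval of length $d$ between two consecutive ones meets $F_{\ell,\xi}$ only if $d\le2K\ell$. Its contribution is thus at most $\sum_{2K\ell\ge d}d/\ell\le4K$. The number of these intervals, integrated over the lines parallel to $\xi$, is at most $\HH(J_v)$. This proves the claim.

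\emph{Step 2. Let $x\notin Z$, and let $Q\subset B(x,K\ell)$ be a light cube of side $\ell$ which is not terminal. Then there is a light cube $Q'\subset B(x,2K\ell)$ of side $2\ell$ with $|r_Q(x)-r_{Q'}(x)|\le C\varepsilon\ell^\vartheta$.}

Choose $y\in Q$ and $w\in B(0,K\ell/2)$ independently and uniformly, and put $z:=y+w$. By the symmetry $w\mapsto-w$, the segment $[y,z]$ avoids $J_v$ with probability at least $3/8$. In that event, by the slicing properties of $GSBD$ \cite{DM}, almost surely
\begin{equation}\label{slice}
|(v(z)-v(y))\cdot w|\le|w|^2\int_0^1|Ev|(y+sw)\,ds.
\end{equation}
The dyadic cube of side $2\ell$ containing $z$ lies in $B(x,2K\ell)$. We discard four events, each of probability at most $1/16$.
\begin{itemize}
\item This cube is not light. There are at most $LK^{n-1}/c_0$ such cubes, so the probability is at most $C_nL/(c_0K)$. We fix $K$ to make it at most $1/16$.
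\item This cube $Q'$ is light, but $z\notin G_{Q'}$. Here we use \eqref{light}.
\item $y\notin G_Q$.
\item The integral in \eqref{slice} exceeds $C\varepsilon\ell^{-1/q}$, with $C$ large. Indeed its expectation is at most $|Q|^{-1}\int_{B(x,2K\ell)}|Ev|\,dx$, which is bounded by a constant times $\varepsilon\ell^{-1/q}$ because $x\notin Z$.
\end{itemize}
An event of probability at least $1/8$ remains. Hence there are a light cube $Q'$ and a set of pairs $(y,z)\in Q\times Q'$, of measure at least $c\ell^{2n}$, on which
$|(r_{Q'}(z)-r_Q(y))\cdot(z-y)|\le C\varepsilon\ell^{1+\vartheta}$.
By skew-symmetry the expression inside the modulus is $(r_{Q'}-r_Q)(y)\cdot(z-y)$, a polynomial of degree at most two. Its supremum on $B(x,2K\ell)^2$ is controlled by its supremum on any subset of measure $c\ell^{2n}$. Taking $y=x$ and $|z-x|=\ell$ proves the claim.

\emph{Step 3. Conclusion.} For a.e.\ $x\in B\sm Z$ all small dyadic cubes $Q\ni x$ are light, and $r_Q(x)\to v(x)$ as $\ell_Q\to0$ by approximate continuity. Starting from a small cube we iterate Step~2, until we reach a terminal cube or a cube of side $1$. The errors form a geometric series.

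We thus obtain a family $\mathcal F$ of light cubes, with $\sum_{\mathcal F}\ell_Q^{n-1}\le C$, and a constant $C_1\ge1$ with the following property. For a.e.\ $x\in B\sm Z$ there is $Q\in\mathcal F$ such that
\[
x\in B_Q,\qquad|v(x)-r_Q(x)|\le C_1\varepsilon,
\]
where $B_Q$ is the concentric ball of radius $\rho=K\ell_Q$. Let $t_i:=2^iC_1\varepsilon$, $i\ge1$. Almost all of $\{t_i\le|v|\le2t_i\}\sm Z$ is contained in the union over $Q\in\mathcal F$ of the sets
\[
T_{Q,i}:=\{x\in B_Q:t_i/2\le|r_Q(x)|\le3t_i\}.
\]
Fix $Q$, and put $A:=\nabla r_Q$ and $d:=|A|\rho$, with the operator norm. If $t_i\ge8d$ and $T_{Q,i}\neq\emptyset$, then the value of $|r_Q|$ at the centre is between $t_i/4$ and $4t_i$. This occurs for at most five indices, and for these we cover $T_{Q,i}$ by $B_Q$.

Let $t_i<8d$. The skew-symmetric matrix $A$ acts on some $2$-plane as $|A|$ times a rotation, and preserves its orthogonal complement. Hence $T_{Q,i}$ lies within distance $3\rho t_i/d$ of an affine subspace of dimension $n-2$. It can therefore be covered by a family of size $C\rho^{n-1}t_i/d$.

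The sum of all these sizes, over $i$ and $Q$, is at most a constant $C_2$. For some $i\le2C_2/\eta+1$ the sum over $Q$ is then at most $\eta/2$, and we take $t:=t_i$.
\end{proof}

For $E\subset B$ of finite perimeter, $\partial^*E$ denotes the reduced boundary in $B$, $\nu_E$ the inner normal, and $E^{(1)}$ the set of points of $B$ where $E$ has density one. Convergence of sets is in measure.

\begin{lemma}\label{sublevel}
Let $v\in GSBD^q(B)$ and $t>0$. Let $U$ be a set of finite perimeter containing almost all of $\{t\le|v|\le2t\}$. Then $P:=\{|v|<t\}\sm U$ has finite perimeter and $\partial^*P\subset J_v\cup\partial^*U$.
\end{lemma}

\begin{proof}
For $\HH$-a.e.\ $x\notin J_v$ the measure $\HH\llcorner J_v+|Ev|^qdx$ of $B(x,s)$ is $o(s^{n-1})$. By \eqref{korn} there are rigid motions $r_i$ with $|v-r_i|\le2^{-i\vartheta}$ on $B(x,2^{-i})$, outside sets of vanishing relative measure; here $\vartheta=1-1/q$. Thus $|r_{i+1}-r_i|\le C2^{-i\vartheta}$ on this ball. It follows that $r_i(x)$ converges and $2^{-i}\nabla r_i\to0$, so $v$ has an approximate limit $c$ at $x$.

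If $U$ has density $0$ at such a point, then $P$ has density $1$ when $|c|<2t$, and density $0$ when $|c|>t$. If $U$ has density $1$, then $P$ has density $0$. We conclude by Federer's criterion for sets of finite perimeter.
\end{proof}

Fix $x_0\in\Omega'$ and $\nu_0\in\Sn$, and omit the argument $x_0$ in $\varphi$, $\varphi_0$, and $h$. Put $B^\pm:=\{y\in B:\pm y\cdot\nu_0>0\}$ and $\alpha:=\HH(B\cap\nu_0^\perp)$.

\begin{lemma}\label{flat}
Let $E_j\to B^+$ be sets of finite perimeter and let $a_j\in\hat\RR^m$. Then
\[
\liminf_{j\to\infty}\Big(\int_{\partial^*E_j}\varphi(a_j,\nu_{E_j})-\alpha\varphi(a_j,\nu_0)\Big)\ge0.
\]
If the difference tends to $0$, then $\HH(\partial^*E_j)\to\alpha$ and $\int_{\partial^*E_j}|\nu_{E_j}-\nu_0|\to0$.
\end{lemma}

\begin{proof}
By passing to subsequences we may assume that the perimeters are bounded and that $a_j\to a$, and then that $a_j=a$. Let $z$ be a subgradient of $\varphi(a,\cdot)$ at $\nu_0$. By $(\varphi_2)$, $G(\nu):=\varphi(a,\nu)-z\cdot\nu$ is nonnegative on $\Sn$ and vanishes only at $\nu_0$. For $\zeta\in C_c(B;[0,1])$,
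\[
\int_{\partial^*E_j}\varphi(a,\nu_{E_j})=\int_{\partial^*E_j}\big((1-\zeta)\varphi(a,\nu_{E_j})+\zeta G(\nu_{E_j})\big)+z\cdot\int\zeta\,dD1_{E_j}.
\]
The last term tends to $\varphi(a,\nu_0)\int_{\nu_0^\perp}\zeta$. Letting $\zeta\uparrow1$ gives the inequality. In the case of equality it gives $\int_{\partial^*E_j}G(\nu_{E_j})\to0$, from which the other assertions follow.
\end{proof}

\section{Blow-up and convergence of the internal variables}

Let $x_0\in\Omega\cup\partial_0\Omega$ and $\rho_j\to0$. We rescale functions and sets to $B$ through the map $y\mapsto x_0+\rho_jy$, leaving the values of the functions unchanged. Let $\Omega_j\subset B$ and $X_j$ be the rescalings of $\Omega$ and $X$.

If $x_0\in\Omega$, then $\Omega_j=B$ for large $j$. In the \emph{boundary case} $x_0\in\partial_0\Omega$ we assume that $x_0$ is in the reduced boundary of $\Omega$ and that $\nu_0$ is the inner normal. Then $\Omega_j\to B^+$, and these sets have the two properties at the end of Lemma~\ref{flat}.

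On sets of bounded $\HH$-measure, freezing the first argument of $\varphi$ at $x_0$ changes integrals by $o(1)$. We do this without further mention. We put $\beta:=1-1/p$, $B_s:=B(0,s)$, and
\[
\mu_j(v;F):=\rho_j^{1-p}\int_F|\D v|^p\,dy+\HH(J_v\cap F).
\]

\begin{definition}\label{bu}
A sequence $u_j\in X_j$ is a \emph{blow-up sequence with opening} $a\in\hat\RR^m$ if there are $r_j^\pm\in\Rg$ and sets of finite perimeter $P_j^\pm\subset B$ such that
\begin{itemize}
\item[(B1)] $\HH(J_{u_j})$ is bounded and $\D u_j\to0$ in $L^1(B)$;
\item[(B2)] $|B^\pm\sm P_j^\pm|\to0$, $\HH(\partial^*P_j^\pm\sm J_{u_j})\to0$, and $\|u_j-r_j^\pm\|_{L^\infty(P_j^\pm)}=o(\rho_j^\beta)$;
\item[(B3)] $r_j^+-r_j^-\to a$ uniformly on $B$; if $a=0$, then $r_j^+=r_j^-$ and $P_j^+=P_j^-$; in the boundary case $r_j^-=0$ and $B\sm\Omega_j\subset P_j^-$;
\item[(B4)] $\mu_j(u_j;B\sm B_{s_j})\to0$ whenever $s_j\to1$.
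\end{itemize}
\end{definition}

If $a\ne0$, the sets $P_j^\pm$ are disjoint for large $j$, so that $P_j^\pm\to B^\pm$ and $P_j^+\subset\Omega_j$. In all cases we can define $\tilde u_j\in X_j$ by $\tilde u_j:=r_j^\pm$ on $P_j^\pm$ and $\tilde u_j:=u_j$ elsewhere.

We say that a property holds \emph{if $k_j$ grows fast enough} when there are integers $K_j$, depending on $x_0$ and $(\rho_j)$, such that it holds whenever $k_j\ge K_j$ for large $j$. Countably many such requirements can be met at once.

\begin{lemma}\label{blowup}
Let $u_k\to(u,\Sigma)$ and let $R\subset\Omega\cup\partial_0\Omega$ be rectifiable. For $\HH$-a.e.\ $x_0\in R$, with $\nu_0$ normal to $R$, and for every sequence $\rho_j\to0$, the rescalings of $u_{k_j}$ form a blow-up sequence if $k_j$ grows fast enough. The opening is $\infty$ on $\Sigma$, is $[u](x_0)$ (oriented by $\nu_0$) on $J_u\sm\Sigma$, and is $0$ elsewhere.
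\end{lemma}

\begin{proof}
Let $\mu$ and $g$ be the two limits in Definition~\ref{conv}(c). By the differentiation theorems for measures and the structure of Caccioppoli partitions \cite{AFP}, the following holds at a.e.\ $x_0\in R$.
\begin{itemize}
\item The $(n-1)$-dimensional blow-ups of $\mu$ and of $\HH\llcorner J_u$ converge to finite multiples of $\HH\llcorner\nu_0^\perp$. The second multiple is zero if $x_0\notin J_u$, and $\nu_u(x_0)=\pm\nu_0$ otherwise.
\item $\int_{B(x_0,\rho)}(g^{p/q}+|\D u|^p)\,dx=o(\rho^{n-1})$.
\item There are indices $l^\pm$, equal if and only if $x_0\notin\Sigma$, such that the rescalings of $V_{l^\pm}$ fill $B^\pm$ in the limit. Moreover $x_0$ is outside the null sets of Definition~\ref{conv}(b).
\end{itemize}
For $k_j$ growing fast enough, the first property gives (B4) and the bound in (B1).

Let $\bar u_j$ be the rescalings of $u$. Then $\|\D\bar u_j\|_p=o(\rho_j^\beta)$. We apply \eqref{korn} on $B$ if $x_0\notin J_u$, and otherwise on the caps $B\cap\{\pm y\cdot\nu_0>s\}$, $0<s<1$. The maps obtained for different values of $s$ differ by $o(\rho_j^\beta)$. So there are $\bar r_j^\pm\in\Rg$ with $\rho_j^{-\beta}(\bar u_j-\bar r_j^\pm)\to0$ in measure on $B^\pm$. They coincide if $x_0\notin J_u$, and tend uniformly to the two traces of $u$ at $x_0$ otherwise.

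Let $u_j$ be the rescaling of $u_{k_j}$, and let $r_j^\pm$ be the sum of $\bar r_j^\pm$ and of the rescaling of $r_{k_j}^{l^\pm}$. If $k_j$ grows fast enough, $r_j^+-r_j^-$ has the stated limit and
\[
v_j^\pm:=\rho_j^{-\beta}(u_j-r_j^\pm)\to0\quad\text{in measure on }B^\pm.
\]
Moreover, by H\"older's inequality,
\begin{align*}
\int_B|\D v_j^\pm|^q\,dy&=\rho_j^{\frac qp-n}\int_{B(x_0,\rho_j)}g\,dx+o(1)\\
&\le C\Big(\rho_j^{1-n}\int_{B(x_0,\rho_j)}g^{p/q}\,dx\Big)^{q/p}+o(1)\to0.
\end{align*}
This completes (B1). In the boundary case $u_j=0$ outside $\Omega_j$, so $r_j^-=o(\rho_j^\beta)$ uniformly, and we subtract $r_j^-$ from both maps.

Choose $\varepsilon_j\to0$ with $\|\D v_j^\pm\|_q\le\varepsilon_j$ and $|B^\pm\cap\{|v_j^\pm|\ge\varepsilon_j\}|\to0$. We apply Lemma~\ref{gap} to $v_j^\pm$ in case (L), and to $(|v_j^\pm|,0,\dots,0)$ in case (N), with $\eta_j\to0$ so slowly that $C_0\varepsilon_j\to0$. The unions $U_j^\pm$ of the covering balls have vanishing volume and perimeter. In the boundary case we replace $U_j^-$ by $U_j^-\cap\Omega_j$, which has the same properties since $\Omega$ is Lipschitz. Lemma~\ref{sublevel} now provides the sets $P_j^\pm$. When $a=0$ we use $P_j^-$ for both signs.
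\end{proof}

\begin{lemma}\label{glue}
Let $u_j$ be a blow-up sequence. Let $z_j\in X_j$ be equal to $r_j^\pm$ on $B^\pm$, outside sets of vanishing measure. Then there are $s_j\to1$ and $v_j\in X_j$ such that $v_j=z_j$ in $B_{s_j}$, $v_j=u_j$ near $\partial B$, and $\mu_j(v_j;B\sm B_{s_j})\to0$.
\end{lemma}

\begin{proof}
Let $\delta_j\to0$ so slowly that $\|\tilde u_j-u_j\|_\infty=o(\delta_j\rho_j^\beta)$ and $|\{z_j\ne\tilde u_j\}|=o(\delta_j)$. Choose $s_j\in(1-3\delta_j,1-2\delta_j)$ such that the inner trace of $z_j$ and the outer trace of $\tilde u_j$ on $\partial B_{s_j}$ agree outside a set of $\HH$-measure $o(1)$. Let $\zeta_j$ be a cut-off function between $B_{1-2\delta_j}$ and $B_{1-\delta_j}$, with $|\nabla\zeta_j|\le2/\delta_j$. Set $v_j:=u_j+\zeta_j(\tilde u_j-u_j)$ outside $B_{s_j}$. The conclusion follows from (B2) and (B4).
\end{proof}

We now estimate the cost of attaching fragments back to the main parts $P_j^\pm$. This is the only place where $(\varphi_3)$ is used. It provides $\lambda\in(0,1)$ and an even Lipschitz function $\chi$ on $\RR^m$, \emph{constant in case} (L), such that
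\begin{equation}\label{chi}
\begin{gathered}
\tfrac\kappa2\le\chi(b)\le h(b,\nu)-\tfrac\kappa2,\qquad|\chi(a+b)-\chi(a)|\le\chi(b),\\
h(a+b,\nu)-h(a,\nu)\le\lambda\chi(b)
\end{gathered}
\end{equation}
for all $a,b,\nu$. In case (L) take $\chi:=1-\kappa/2$. In case (N) the function
$\omega(b):=\sup_{a,\nu}|h(a+b,\nu)-h(a,\nu)|$
is even, subadditive, bounded, tends to $0$ as $b\to0$, and satisfies $\omega(b)\le h(b,\nu)-\kappa$. Choose $L$ with $\omega(c)\le L|c|+\kappa/4$ for all $c$, and take
\[
\chi(b):=\tfrac\kappa2+\inf_c\big(\omega(b-c)+L|c|\big).
\]
Then $\chi-\kappa/2$ is subadditive and $\omega+\kappa/4\le\chi\le\omega+\kappa/2$, which gives \eqref{chi}.

We put $\Lambda:=2(\max h+2)/\kappa$. For a rectifiable set $S\subset B$ and a bounded Borel weight $\theta$ we write
\[
\A(S):=\int_S\varphi_0(\nu_S),\qquad\Per_\theta(E):=\int_{\partial^*E}\theta\,\varphi_0(\nu_E).
\]
By a \emph{blow-up pair} we mean a sequence $(u_j,\gamma_j)$ with the following properties. The $\gamma_j$ are rescalings of elements of $\G$, $\int_B\gamma_j$ is bounded, $\phi[u_j]\le\gamma_j$, and $u_j\in X_j$ satisfies (B1)--(B3) with $\Gamma_j:=\{\gamma_j>0\}$ in place of $J_{u_j}$. We often omit the index $j$.

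\begin{lemma}\label{clean}
Let $(u,\gamma)$ be a blow-up pair. Let $\theta$ be Borel weights with $\lambda\le\theta\le1$ on $\Gamma$ and $\theta=\Lambda$ outside $\Gamma$. Let $D^\pm\subset B$ be disjoint sets with bounded perimeters such that
\begin{equation}\label{inward}
\Per_\theta(D^\pm)\le\inf\{\Per_\theta(D):D^\pm\cap P^\pm\subset D\subset D^\pm\}+o(1).
\end{equation}
Put $I:=(D^+)^{(1)}\cup(D^-)^{(1)}$, and let $z:=r^\pm$ on $D^\pm$ and $z:=\tilde u$ elsewhere. Then
\begin{equation}\label{cleanineq}
\int_B(\phi[z]-\gamma)^++\A(J_z\sm\Gamma)+\frac\kappa2\A(\Gamma\cap I)\le\int_I\gamma+o(1).
\end{equation}
\end{lemma}

\begin{proof}
We have $\HH(J_{\tilde u}\sm\Gamma)\to0$ and $\|\tilde u-u\|_\infty\to0$. Since $\gamma$ is at least the activation energy on $\Gamma$,
\begin{equation}\label{onGamma}
\varphi([\tilde u],\nu_\Gamma)\le\gamma+o(1)\quad\text{uniformly on }\Gamma,
\end{equation}
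including the points where the jump vanishes.

Define $f^\pm:=\chi(\tilde u-r^\pm)1_{B\sm P^\pm}$. These are uniformly bounded $SBV$ functions with $\nabla f^\pm\to0$ in $L^1$. In case (N) this follows from (B1), and in case (L) from the fact that $\chi$ is constant. Their jump sets lie in $\Gamma$ up to sets of measure $o(1)$.

On $\Gamma$ we have $|[f^\pm]|\le\chi([\tilde u])$. This is trivial where $P^\pm$ has density one, follows from \eqref{chi} where it has density zero, and is an equality on $\partial^*P^\pm$. By \eqref{chi} and \eqref{onGamma},
\begin{equation}\label{jumpf}
|[f^\pm]|\,\varphi_0\le\gamma-\tfrac\kappa2\varphi_0+o(1)\quad\text{on }\Gamma.
\end{equation}

Let $\bar f^\pm$ be the inner trace of $f^\pm$ on $\partial^*D^\pm$, extended by zero. Testing \eqref{inward} with $D^\pm\cap\{f^\pm\le s\}$ we obtain, for a.e.\ $s\in(0,\sup\chi)$ and with an error independent of $s$,
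\[
\int_{\partial^*D^\pm\cap\{\bar f^\pm>s\}}\theta\varphi_0\le\int_{(D^\pm)^{(1)}\cap\partial^*\{f^\pm>s\}}\theta\varphi_0+o(1).
\]
We integrate in $s$ and add the two signs. The coarea formula and \eqref{jumpf} give
\begin{equation}\label{trace}
\int_B\theta(\bar f^++\bar f^-)\varphi_0\le\int_I\gamma-\frac\kappa2\A(\Gamma\cap I)+o(1).
\end{equation}

It remains to bound the first two terms of \eqref{cleanineq} by the left-hand side of \eqref{trace}. The function $z$ has no jump on $I$. Outside $I$, $[z]-[\tilde u]$ is the sum, with suitable signs, of the inner traces $b^\pm$ of $\tilde u-r^\pm$ on $\partial^*D^\pm$, extended by zero. Where $b^\pm\ne0$ the inner side is not in $P^\pm$, and so $\bar f^\pm=\chi(b^\pm)\ge\kappa/2$.

On $\Gamma$, \eqref{chi} and \eqref{onGamma} therefore yield
\[
(\phi[z]-\gamma)^+\le\lambda(\bar f^++\bar f^-)\varphi_0+o(1).
\]
On $J_z\sm(\Gamma\cup J_{\tilde u})$ one of the $b^\pm$ is nonzero, and the choice of $\Lambda$ yields $\phi[z]+\varphi_0\le\Lambda(\bar f^++\bar f^-)\varphi_0$. The set $J_{\tilde u}\sm\Gamma$ contributes $o(1)$. This proves \eqref{cleanineq}.
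\end{proof}

\begin{lemma}\label{onesheet}
Let $(u,\gamma)$ be a blow-up pair with opening $a\ne0$. There are sets $E\subset\Omega_j$ with $E\to B^+$ and
\[
\int_{\partial^*E}\varphi(a,\nu_E)+\frac\kappa2\A(\partial^*E\,\triangle\,\Gamma)\le\int_B\gamma+o(1).
\]
\end{lemma}

\begin{proof}
Let $\theta=1$ on $\Gamma$ and $\theta=\Lambda$ elsewhere. Let $E$ minimize $\Per_\theta$, up to $1/j$, among the sets with $P^+\subset E\subset B\sm P^-$. Then $D^+:=E$ and $D^-:=B\sm E$ satisfy \eqref{inward}. In Lemma~\ref{clean} we have $J_z=\partial^*E$, $[z]=r^+-r^-$, and $I=B\sm\partial^*E$. It suffices to add $\int_{\partial^*E}\gamma$ to both sides of \eqref{cleanineq}.
\end{proof}

\begin{lemma}\label{lsc}
Let $u_k\to(u,\Sigma)$, and let $\gamma_k\in\G$ be bounded in $\|\cdot\|_1$, with $\phi[u_k]\le\gamma_k$. If $\gamma_k\HH$ converges weakly$^*$ to $\mu$, then $\mu\ge\phi[u,\Sigma]\HH$.
\end{lemma}

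\begin{proof}
By Lemmas~\ref{blowup}, \ref{onesheet}, and \ref{flat}, at a.e.\ $x_0\in J_u\cup\Sigma$ we have
$\liminf_{\rho\to0}\rho^{1-n}\mu(\overline B(x_0,\rho))\ge\alpha\,\phi[u,\Sigma](x_0)$.
The conclusion follows by differentiation of measures.
\end{proof}

We now adapt the convergence of internal variables of \cite[Section~4]{DZ}, itself modelled on \cite{DFT}. Fix $\gamma_0\in\G$. We consider sequences $\gamma_k\in\G$ with $\gamma_k\ge\gamma_0$ and $\|\gamma_k\|_1$ bounded.

\begin{definition}\label{sigma}
A function $g$ is \emph{attained} by $(\gamma_k)$ if $g=\phi[w,\Sigma]$ for some sequence $w_k\to(w,\Sigma)$ with $\phi[w_k]\le\gamma_k$. We say that $\gamma_k$ \emph{$\sigma$-converges} to $\gamma$ if
\begin{itemize}
\item[(a)] $g\le\gamma$ for every $g$ attained by a subsequence;
\item[(b)] $\gamma=\gamma_0\vee\sup_ig_i$, for countably many $g_i$ attained by the whole sequence.
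\end{itemize}
\end{definition}

\begin{lemma}\label{helly}
If $\gamma_k$ $\sigma$-converges to $\gamma$, then $\gamma\in\G$ and $\|\gamma\|_1\le\liminf_k\|\gamma_k\|_1$. Let $t\mapsto\gamma_k(t)\in\G$ be increasing, with $\gamma_k(0)\geq\gamma_0$ and $\|\gamma_k(T)\|_1$ bounded. Then a subsequence $\sigma$-converges at every $t\in[0,T]$, and the limit is increasing in $t$.
\end{lemma}

\begin{proof}
If $\gamma$ has the form (b), then by Lemma~\ref{lsc} every weak$^*$ cluster point of $\gamma_k\HH$ dominates $\gamma\HH$. This gives the first assertion.

For a subsequence $\mathbf s$ of a given sequence, let $e(\mathbf s)$ be the supremum of $\|\gamma_0\vee g_1\vee\dots\vee g_l\|_1$ over all finite families attained by $\mathbf s$. This number is uniformly bounded, does not decrease on passing to subsequences, and ignores finitely many terms. Choose nested subsequences with $e(\mathbf s_{i+1})\ge\sup_{\mathbf s\subset\mathbf s_i}e(\mathbf s)-1/i$. Then $e$ takes the same value on the diagonal sequence and on all its subsequences. Define $\gamma$ by (b), using a countable family which realizes this value. Maximality gives (a). Thus $\sigma$-convergent subsequences exist. By (a) and (b), $\sigma$-limits preserve inequalities.

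We can now obtain $\sigma$-convergence on a countable dense set of times containing $0$ and $T$. For all but countably many $t$, the supremum of the limits at earlier times equals the infimum of the limits at later times, since their integrals agree. At these $t$ conditions (a) and (b) hold for the common value. A diagonal argument takes care of the remaining times.
\end{proof}

\section{The discrete-time problems and proof of the main result}

Let $t_k^i:=iT/k$ and $(u_k^0,\gamma_k^0):=(u_0,\gamma_0)$. For $i=1,\dots,k$ let $u_k^i$ solve
\begin{equation}\label{incr}
\min_{u\in X}\big\{\W(t_k^i,u)+\|\phi[u]\vee\gamma_k^{i-1}\|_1\big\},
\end{equation}
and put $\gamma_k^i:=\phi[u_k^i]\vee\gamma_k^{i-1}$. A solution exists by Lemmas~\ref{compact} and~\ref{lsc}. The pair $(u_k^i,\gamma_k^i)$ is globally stable at time $t_k^i$. The same minimization at time $0$ shows that stable initial data exist.

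We set $(u_k(t),\gamma_k(t)):=(u_k^i,\gamma_k^i)$, where $i\le k$ is the largest index with $t_k^i\le t$. Testing \eqref{incr} with $u_k^{i-1}$ gives, for every node $s$ and every $t\in[s,T]$,
\begin{equation}\label{upper}
\E(t)(u_k(t),\gamma_k(t))\le\E(s)(u_k(s),\gamma_k(s))+\int_s^t\Pw(\tau,u_k(\tau))\,d\tau.
\end{equation}
Stability bounds $\|\D u_k(t)\|_p$, and then \eqref{upper} bounds $\|\gamma_k(t)\|_1$, uniformly in $k$ and $t$. In the definition of $Y$ we take $C_*$ so large that $\|\D v\|_p\le C_*$ whenever $\W(t,v)\le\W(t,u_k(t))+\|\gamma_k(T)\|_1$ for some $k$ and $t$.

We first show that the discrete solutions almost solve the incremental problems of a suitable coarse subdivision.

\begin{lemma}\label{coarse}
There are numbers $\varepsilon_N\to0$ and, for $k\ge N$, nodes $0=s_k^{N,0}\le\dots\le s_k^{N,N+1}=T$ such that, writing $s^i:=s_k^{N,i}$,
\[
\sum_{i=1}^{N+1}\int_{s^{i-1}}^{s^i}\big(\Pw(t,u_k(t))-\Pw(t,u_k(s^i))\big)\,dt\le\varepsilon_N.
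\]
\end{lemma}

\begin{proof}
Let $H:=\lceil k/N\rceil$. For each residue class modulo $H$, take $0$, $T$, and the nodes $t_k^i$ with $i$ in that class, repeating $T$ if necessary. The mean of the left-hand side over the $H$ classes is
\[
\frac1H\sum_{l=1}^H\int_0^T\big(\Pw(t,u_k(t))-\Pw(t,u_k(t+lT/k))\big)\,dt.
\]
Extend $\Pw$ by zero for $t\notin[0,T]$. After a change of variables, this mean is at most
\[
\varepsilon_N:=\sup_{0\le s\le2T/N}\int_\RR\|\Pw(t,\cdot)-\Pw(t-s,\cdot)\|_Y\,dt,
\]
which tends to zero by the continuity of translations in $L^1(\RR;Y)$.
\end{proof}

For an open set $O\subset\Omega'$ let $d_k^{N,i}(O)$ be the supremum of
\[
\W(s^i,u_k(s^i))-\W(s^i,v)+\int_O\Big(\gamma_k(s^i)-\gamma_k(s^{i-1})-\big(\phi[v]-\gamma_k(s^{i-1})\big)^+\Big)
\]
over all $v\in X$ equal to $u_k(s^i)$ outside a compact subset of $O$. Put $d_k^N:=\sum_id_k^{N,i}$. The integrand is nonnegative wherever $\phi[v]=\phi[u_k(s^i)]$. Hence these set functions are nonnegative, increasing, and superadditive on disjoint sets.

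Only functions with $\|\D v\|_p\le C_*$ matter in the supremum. By \eqref{upper} and by stability at time $s^{i-1}$, the displayed quantity is at most
$\int_{s^{i-1}}^{s^i}(\Pw(t,u_k(t))-\Pw(t,v))\,dt$.
Since $v=u_k(s^i)$ outside $O$, Lemma~\ref{coarse} gives
\begin{equation}\label{dbound}
d_k^N(O)\le\varepsilon_N+C\int_0^T\|\D\dot\psi(t)\|_{L^p(O\cap\Omega)}\,dt.
\end{equation}

We now fix, for the rest of the section, a subsequence of $k$ along which
\begin{itemize}
\item $\gamma_k(t)$ $\sigma$-converges to some $\gamma(t)$ for every $t$, and $\gamma_k(T)\HH$ converges weakly$^*$;
\item for all $N$ and $i$, the times $s_k^{N,i}$ converge, and $u_k(s_k^{N,i})$ converges in the sense of Definition~\ref{conv};
\item for all $N$, $d_k^N(O)$ converges for every ball $O\subset\Omega'$ with rational centre and radius.
\end{itemize}

\begin{lemma}\label{deficit}
Let $\sigma_N(x):=\limsup_{\rho\to0}\limsup_k\rho^{1-n}d_k^N(B(x,\rho))$. Then $\inf_N\sigma_N(x)=0$ for $\HH$-a.e.\ $x\in\Omega'$.
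\end{lemma}

\begin{proof}
Let $\tau,\eta>0$. Every point of $\{\sigma_N>\tau\}$ lies in a rational ball $O$, of radius $\rho<\eta$, with $\lim_kd_k^N(O)>\tau(\rho/2)^{n-1}$. Choose disjoint balls of this kind whose fivefold dilations cover the set. Superadditivity and \eqref{dbound} give $\sum\rho^{n-1}\le C/\tau$, so that the total volume of the balls is at most $C\eta/\tau$. Using \eqref{dbound} again and letting $\eta\to0$, we get $\HH(\{\sigma_N>\tau\})\le C\varepsilon_N/\tau$. Hence $\{\inf_N\sigma_N>\tau\}$ is $\HH$-null.
\end{proof}

The next theorem is the core of the argument. It describes the whole discrete crack, accumulated up to the final time.

\begin{theorem}\label{sheet}
Let $R\subset\Omega\cup\partial_0\Omega$ be rectifiable. For $\HH$-a.e.\ $x_0\in R$, with $\nu_0$ normal to $R$, the following holds. Let $\rho_j\to0$, let $k_j$ grow fast enough, and let $\Gamma_j$ be the rescaling of $\{\gamma_{k_j}(T)>0\}$. Then one of the following alternatives holds along a subsequence of $j$.
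\begin{itemize}
\item[(I)] There are sets $A_j\to B$ such that $\Gamma_j\cap A_j^{(1)}=\emptyset$ and $\A(\partial^*A_j)\to0$.
\item[(II)] There are disjoint sets $A_j^\pm\to B^\pm$ and rectifiable sets $S_j$ such that $\Gamma_j\cap(A_j^\pm)^{(1)}=\emptyset$, $\A(S_j)\to\alpha\varphi_0(\nu_0)$, and $\A(\partial^*A_j^\pm\sm S_j)\to0$.
\end{itemize}
\end{theorem}

\begin{proof}
Almost every $x_0\in R$ has the following properties.
\begin{itemize}
\item Lemma~\ref{blowup} applies to all the sequences $u_k(s_k^{N,i})$, and $\inf_N\sigma_N(x_0)=0$.
\item The weak$^*$ limit of $\gamma_k(T)\HH$ has finite upper $(n-1)$-density.
\item The measures $(b_0+|\D\psi(\lim_ks_k^{N,i})|^p)1_\Omega\,dx$ have zero $(n-1)$-density.
\item Either $\{\gamma_0>0\}$ has zero $(n-1)$-density, or this is true of its symmetric difference with a hypersurface through $x_0$ with normal $\nu_0$. This hypersurface is $C^1$ if $x_0\in\Omega$, and is $\partial\Omega$ in the boundary case.
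\end{itemize}
We let $k_j$ grow fast enough for all $N$ at once. Fix $N$ with $\sigma_N(x_0)\le1$. Constants $C$ will not depend on $N$ or $i$, whereas the terms $o(1)$, as $j\to\infty$, may depend on $N$.

Let $u^i$ and $\gamma^i$ be the rescalings of $u_{k_j}(s^i)$ and $\gamma_{k_j}(s^i)$. Put $\Gamma^i:=\{\gamma^i>0\}$ and $\delta^i:=\rho_j^{1-n}d_{k_j}^{N,i}(B(x_0,\rho_j))$. Then $u^i$ is a blow-up sequence with some opening $a^i$, $(u^i,\gamma^i)$ is a blow-up pair, and
\begin{equation}\label{sumdelta}
\textstyle\sum_i\delta^i\le\sigma_N(x_0)+o(1).
\end{equation}
Let $z$ be as in Lemma~\ref{glue} for the sequence $u^i$, with $\D z\in\{0,\D u^i\}$ a.e. We use the function given by that lemma in the definition of $d_{k_j}^{N,i}$. By $(W_2)$ and the third property above, it increases the bulk energy by at most $o(\rho_j^{n-1})$. Therefore
\begin{equation}\label{locmin}
\int_B(\gamma^i-\gamma^{i-1})\le\int_B(\phi[z]-\gamma^{i-1})^++\delta^i+o(1).
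\end{equation}

For $i=0,\dots,N+1$ we construct a rectifiable set $S$ and disjoint sets $A^\pm$ of finite perimeter with $\Gamma^i\cap(A^\pm)^{(1)}=\emptyset$. They will be of one of two types.
\begin{itemize}
\item Type I: $A^+\to B$ and $A^-=S=\emptyset$.
\item Type II: $A^\pm\to B^\pm$ and $A^+\subset\Omega_j$.
\end{itemize}
We use the weight $\theta^i$ equal to $\lambda$ on $\Gamma^i\cap S$, to $1$ on $\Gamma^i\sm S$, and to $\Lambda$ outside $\Gamma^i$. The quantity to be controlled is
\[
\Psi^i:=\Per_{\theta^i}(A^+)+\Per_{\theta^i}(A^-)-2\lambda\A(S).
\]
The estimates below show inductively that all the areas involved are bounded in $j$.

Any Borel set $Z$ lies in an open set $U$ with $|U|\le1/j$ and $\HH(\partial^*U)\le C\HH(Z)+1/j$. By \emph{removing} $Z$ we mean subtracting $U$ from $A^\pm$. This increases $\Psi^i$ by at most $C\HH(Z)+o(1)$.

\emph{Step 0: the initial time.} If $\{\gamma_0>0\}$ has zero density at $x_0$, we remove $\Gamma^0$ from $B$ and obtain type~I. Otherwise let $S$ be the rescaled hypersurface. We remove $\Gamma^0\sm S$ from its two sides and obtain type~II, with $\A(S)\to\alpha\varphi_0(\nu_0)$. In both cases $\Psi^0\le o(1)$.

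\emph{Step 1: from $i-1$ to $i$, when the type is II or $a^i=0$.} We keep the type and the set $S$, so that $\theta^i\le\theta^{i-1}$. Let $P^\pm$ and $r^\pm$ be associated with $u^i$. Let $D^\pm$ minimize $\Per_{\theta^i}$, up to $1/j$, among the sets between $A^\pm\cap P^\pm$ and $A^\pm$. Then \eqref{inward} holds, $|A^\pm\sm D^\pm|\to0$, and
\[
\Per_{\theta^i}(D^\pm)\le\Per_{\theta^{i-1}}(A^\pm)+o(1).
\]
Let $z$ and $I$ be as in Lemma~\ref{clean}. By (B3) and the definition of the two types, $z$ belongs to $X_j$ and is admissible in \eqref{locmin}. On $I$ both $\phi[z]$ and $\gamma^{i-1}$ vanish. Outside $I$ we use
$(\phi[z]-\gamma^{i-1})^+\le\gamma^i-\gamma^{i-1}+(\phi[z]-\gamma^i)^+$.
Thus \eqref{locmin} and \eqref{cleanineq} give
\[
\int_I\gamma^i\le\int_B(\phi[z]-\gamma^i)^++\delta^i+o(1)\le\int_I\gamma^i-\frac\kappa2\A(\Gamma^i\cap I)+\delta^i+o(1).
\]
Hence $\A(\Gamma^i\cap I)\le C\delta^i+o(1)$. We define the new sets $A^\pm$ by removing $\Gamma^i\cap I$ from $D^\pm$, and obtain
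\begin{equation}\label{step}
\Psi^i\le\Psi^{i-1}+C\delta^i+o(1).
\end{equation}
It is essential that the coefficient of $\Psi^{i-1}$ is one, because this step is repeated up to $N+1$ times.

\emph{Step 2: from $i-1$ to $i$, when the type is I and $a:=a^i\ne0$.} Write $A:=A^+$ and $\tau:=\Psi^{i-1}+\delta^i$, so that $\A(\partial^*A)\le\tau$. In \eqref{locmin} take $z:=r^+$ on $B^+$ (on $\Omega_j$ in the boundary case) and $z:=r^-$ elsewhere. Since $\gamma^{i-1}=0$ on $A^{(1)}$, we get
\[
\int_{A^{(1)}}\gamma^i\le\alpha\varphi(a,\nu_0)+\tau+o(1).
\]
Let $\hat u:=u^i$ on $A$ and $\hat u:=r^-$ on $B\sm A$. Let $\hat\gamma$ be equal to $\gamma^i$ on $A^{(1)}$, to the toughness on $\partial^*A$, and to zero elsewhere. With the sets $P^+\cap A$ and $P^-\cup(B\sm A)$, this is a blow-up pair with opening $a$. Its crack is $\hat\Gamma=(\Gamma^i\cap A^{(1)})\cup\partial^*A$.

Let $E$ be given by Lemma~\ref{onesheet}, and put $S:=\partial^*E$. Using also Lemma~\ref{flat}, we obtain
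\begin{equation}\label{birth}
\int_S\varphi(a,\nu_E)\le\alpha\varphi(a,\nu_0)+C\tau+o(1),\qquad\A(S\,\triangle\,\hat\Gamma)\le C\tau+o(1).
\end{equation}
In particular $S\sm\Gamma^i$ and $(\Gamma^i\cap A^{(1)})\sm S$ have measure at most $C\tau+o(1)$. We define $A^+$ and $A^-$ by removing the latter set from $A\cap E$ and from $A\sm E$. These sets are of type~II, and
\begin{equation}\label{step2}
\Psi^i\le C(\Psi^{i-1}+\delta^i)+o(1).
\end{equation}

\emph{Step 3: conclusion.} Step~2 occurs at most once. By \eqref{sumdelta}, \eqref{step}, and \eqref{step2}, both $\Psi^{N+1}$ and the number $\tau$ of Step~2 are at most $C\sigma_N(x_0)+o(1)$. Note that $\Gamma^{N+1}=\Gamma_j$.

Take values $N_l$ with $\sigma_{N_l}(x_0)\to0$ and with the same final type. For each $l$ choose $j_l$ so large that all errors are less than $1/l$, and let $\Psi_l$ be the corresponding value of $\Psi^{N_l+1}$. Then $\limsup_l\Psi_l\le0$. For type~I this is alternative (I).

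For type~II we have $\A(S)\to\alpha\varphi_0(\nu_0)$, either by Step~0 or by \eqref{birth} and Lemma~\ref{flat}. The same lemma gives $\liminf_l\A(\partial^*A^\pm)\ge\alpha\varphi_0(\nu_0)$. Since
\[
\Psi_l\ge\lambda\sum_\pm\big(\A(\partial^*A^\pm)-\A(S)\big)+(1-\lambda)\sum_\pm\A(\partial^*A^\pm\sm S)
\]
and $\lambda<1$, alternative (II) follows.
\end{proof}

We can now transfer the jumps of a competitor onto the discrete cracks.

\begin{lemma}\label{transfer}
For every $t\in[0,T]$ and $v\in X$,
\[
\limsup_{k\to\infty}\W(t,u_k(t))\le\W(t,v)+\|(\phi[v]-\gamma(t))^+\|_1.
\]
\end{lemma}

\begin{proof}
For a ball $O\subset\Omega'$ let $M_k(O)$ be the infimum of
\[
2^pa_1\int_O|\D v'|^p\,dx+\int_O(\phi[v']-\gamma_k(t))^+
\]
over all $v'\in X$ equal to $v$ outside a compact subset of $O$. We claim that
\begin{equation}\label{dens}
F(x):=\limsup_{\rho\to0}\limsup_{k\to\infty}\frac{M_k(B(x,\rho))}{\alpha\rho^{n-1}}\le(\phi[v]-\gamma(t))^+(x)\quad\text{a.e.\ on }J_v.
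\end{equation}
The choice $v'=v$ gives $F\le(\phi[v]-\gamma_0)^+$. By Definition~\ref{sigma}(b) it is then enough to prove that $F\le(\phi[v]-g)^+$ a.e.\ on $R:=J_v\cap\{g>0\}$, when $g=\phi[w,\Sigma]$, $w_k\to(w,\Sigma)$, and $\phi[w_k]\le\gamma_k(t)$.

Take $x_0\in R$ where Theorem~\ref{sheet} applies, and where Lemma~\ref{blowup} applies to $w_k$ and to the constant sequence $v$. Choose $\rho_j$ and $k_j$ realizing $F(x_0)$, with $k_j$ growing fast enough. The rescalings $w_j$ of $w_{k_j}$ have an opening $a\ne0$, with $\varphi(a,\nu_0)=g(x_0)$, and associated sets $P_j^\pm$. Since $J_{w_j}\subset\Gamma_j$, we have $\HH(\partial^*P_j^\pm\sm\Gamma_j)\to0$.

Under alternative (I) the sets $A_j\cap P_j^+$ would tend to $B^+$ with vanishing perimeter, which is impossible. So (II) holds. The sets $E_j^\pm:=A_j^\pm\cap P_j^\pm$ tend to $B^\pm$ and satisfy $\A(\partial^*E_j^\pm\sm S_j)\to0$. By Lemma~\ref{flat} with $a_j=0$, both reduced boundaries exhaust $S_j$ up to sets of measure $o(1)$, and
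\[
\HH(\partial^*E_j^+\sm\partial^*E_j^-)\to0,\quad\HH(\partial^*E_j^+)\to\alpha,\quad\int_{\partial^*E_j^+}|\nu_{E_j^+}-\nu_0|\to0.
\]
On $\partial^*E_j^+\cap\partial^*E_j^-$ the jump of $w_j$ tends uniformly to $a$. There the rescaling of $\gamma_{k_j}(t)$ is at least $\varphi(a,\nu_{E_j^+})-o(1)$.

Let $r_j^\pm$ be the maps associated with the rescalings of $v$. Put $z_j:=r_j^+$ on $E_j^+$ and $z_j:=r_j^-$ elsewhere. Then $z_j\in X_j$, because $E_j^+\subset\Omega_j$. Joining $z_j$ to $v$ by Lemma~\ref{glue}, we get
\[
F(x_0)\le\big(\varphi([v](x_0),\nu_0)-\varphi(a,\nu_0)\big)^+.
\]
This proves \eqref{dens}.

Let $\varepsilon>0$. Choose an open neighbourhood $U$ of $J_v$ such that $\int_{U\cap\Omega}(2^pa_1|\D\psi(t)|^p+2b_0)\,dx<\varepsilon$. By \eqref{dens} and the Vitali--Besicovitch theorem there are finitely many disjoint balls $O\subset U$ which cover $J_v$ up to a set of measure $\varepsilon$ and satisfy
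\[
\limsup_{k\to\infty}M_k(O)<\int_{O\cap J_v}\big((\phi[v]-\gamma(t))^++\varepsilon\big).
\]
Modifying $v$ in these balls and using $(W_2)$, we find $v_k\in X$ with $\|\D v_k\|_p$ bounded and
\begin{multline*}
\limsup_{k\to\infty}\big(\W(t,v_k)+\|(\phi[v_k]-\gamma_k(t))^+\|_1\big)\\
\le\W(t,v)+\|(\phi[v]-\gamma(t))^+\|_1+C\varepsilon,
\end{multline*}
where $C$ does not depend on $\varepsilon$. We test with $v_k$ the stability of $(u_k(t),\gamma_k(t))$ at the last node $\tau_k\le t$. Since $\W(\tau_k,\cdot)-\W(t,\cdot)\to0$ uniformly on sets with bounded strains, the conclusion follows by letting $\varepsilon\to0$.
\end{proof}

The rest of the argument follows the scheme of \cite{DFT,DZ}.

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{helly}, $t\mapsto\gamma(t)$ is increasing and $\gamma(0)=\gamma_0$. The function $\pi(t):=\limsup_k\Pw(t,u_k(t))$ is integrable. For each $t$ we choose a subsequence, depending on $t$, along which this upper limit is a limit and $u_k(t)$ converges to some $(u(t),\Sigma(t))$. For $t=0$ we take $u(0)=u_0$.

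By Definition~\ref{sigma}(a) we have $\phi[u(t)]\le\gamma(t)$. Lemmas~\ref{compact} and~\ref{transfer} show that $(u(t),\gamma(t))$ is globally stable. With $v=u(t)$ they also show that $\W(t,u_k(t))\to\W(t,u(t))$ along the chosen subsequence. Hence $\Pw(t,u(t))=\pi(t)$ by Lemma~\ref{compact}, and in particular this function is measurable.

By \eqref{upper} and Fatou's lemma,
\begin{equation}\label{limsupE}
\limsup_{k\to\infty}\E(t)(u_k(t),\gamma_k(t))\le\E(0)(u_0,\gamma_0)+\int_0^t\Pw(s,u(s))\,ds.
\end{equation}
By Lemmas~\ref{compact} and~\ref{helly} the left-hand side is at least $\E(t)(u(t),\gamma(t))$. Theorem~\ref{lower} gives the opposite inequality in the energy balance.
\end{proof}

\begin{theorem}
Along the subsequence fixed before Lemma~\ref{deficit}, which does not depend on $t$, we have $\W(t,u_k(t))\to\W(t,u(t))$ and $\|\gamma_k(t)\|_1\to\|\gamma(t)\|_1$ for every $t\in[0,T]$.
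\end{theorem}

\begin{proof}
If a subsequence of $u_k(t)$ converges to $(w,\Sigma)$, then $\phi[w]\le\gamma(t)$, and $\W(t,u(t))\le\W(t,w)$ by stability. Hence $\W(t,u(t))\le\liminf_k\W(t,u_k(t))$. Also $\|\gamma(t)\|_1\le\liminf_k\|\gamma_k(t)\|_1$. We conclude by \eqref{limsupE} and the energy balance.
\end{proof}

\section{The remaining restrictions}\label{last}

One would like Theorem~\ref{main} to hold in linearized elasticity under the same subadditivity condition as in case (N), and in particular for every bounded concave law with an activation energy. We have neither proved nor disproved this. The bound $h<2$ serves only to make $\chi$ constant in \eqref{chi}. A small fragment can undergo a large infinitesimal rotation at no elastic cost, so for a nonconstant $\chi$ the functions $f^\pm$ of Lemma~\ref{clean} need not have small gradients.

The theorem of \cite{DZ} also admits, on the prescribed surface, laws that are unbounded, have no activation energy, or impose constraints such as noninterpenetration. These are not covered here. Finally, we have not included dead loads. With free cracks and a bounded law they generally make the energy unbounded from below, since a loaded piece can be cut off and moved arbitrarily far.

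\end{document}
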